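\documentclass{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oct}{\mathbb{O}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\Map}{Map}

\title{The Barratt--Mahowald conjecture for the 13-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $128$ annihilates the $2$-primary torsion in the homotopy groups of $S^{13}$. This is the exponent conjecture of Barratt and Mahowald for that sphere, and to our knowledge the first case to be proved beyond $S^3$ and $S^5$. We also show that $16$ annihilates the $2$-primary torsion in the homotopy groups of $S^7$. Together these results lower Selick's bound for every odd sphere of dimension at least $7$. The proofs combine naturality in the EHP sequence with a formula for composition with $\eta^2$ on $S^7$.
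\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent The orders of the $p$-primary torsion classes in the homotopy groups of a fixed sphere are bounded. The first result of this kind is due to James, who used the EHP sequence to show that $4^n$ annihilates the $2$-primary torsion in $\pi_*(S^{2n+1})$~\cite{James}. At odd primes, Cohen, Moore, and Neisendorfer found the optimal bound $p^n$~\cite{CMN,Neisendorfer}. At the prime $2$, Selick lowered James' bound to $2^{\lceil 3n/2\rceil}$ in 1984~\cite{Selick}, and Richter later refined the factorization behind this result~\cite{Richter}.

Let $\varphi(k)$ count the integers $1\le i\le k$ that are congruent to $0$, $1$, $2$, or $4$ modulo $8$. Barratt and Mahowald conjectured that $2^{\varphi(2n)}$ annihilates the $2$-primary torsion in $\pi_*(S^{2n+1})$; see~\cite{CohenCourse}. Selick's bound agrees with their conjecture for $S^3$ and $S^5$, and exceeds it by a factor of at least $4$ for all larger odd spheres. Since $\varphi(12)=7$, the first part of our main theorem settles the conjecture for $S^{13}$.

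\begin{theorem}\label{thm:main}
The $2$-primary torsion in $\pi_*(S^{13})$ is annihilated by $2^7$. More generally, the $2$-primary torsion in $\pi_*(S^{2n+1})$ is annihilated by $2^{\lceil 3n/2\rceil-1}$ for $n\ge3$, and by $2^{\lceil 3n/2\rceil-2}$ for $n\ge 6$.
\end{theorem}

\noindent Both improvements come from the following statement about $S^7$.

\begin{theorem}\label{thm:seven}
Let $y\in\pi_*(S^7)$ be a $2$-primary torsion class. Then
\begin{enumerate}
\item $16y=0$, and
\item $8E^6y=0$ in $\pi_*(S^{13})$.
\end{enumerate}
\end{theorem}

\noindent The second part is sharp, because $\nu_7$ has order $8$ stably.

\subsection{Hopf invariants}
Section~\ref{sec:hopf} collects two tools. The first is a formula on $S^5$, deduced from Richter's theorem, which shows that a class $x$ with $x\eta^2=0$ satisfies $4x=0$. The second factors the eightfold suspension of a class on $S^6$ through a stunted projective space. The factorization itself is a standard equivariant construction. The point that we add is that the part of it which we need desuspends from $S^{14}$ to $S^{13}$.

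\subsection{Composition with \texorpdfstring{$\eta^2$}{eta squared}}
A map out of $\Omega^kS^7$ commutes with precomposition by $k$-fold suspensions. In Section~\ref{sec:eta} we use the H-space structure of $S^7$ to write $y\eta^2$, for an arbitrary class $y$, in terms of fixed low-dimensional classes composed with double or triple suspensions. Naturality then reduces the value of any map out of $\Omega^2S^7$ or $\Omega^3S^7$ on $y\eta^2$ to a calculation in low stems. In this way we show that James' desuspension of $2y$ is killed by $\eta^2$, and we evaluate the secondary composition that this relation defines.

\subsection{Results}
In Section~\ref{sec:results} we prove Theorems~\ref{thm:main} and~\ref{thm:seven} and tabulate the resulting bounds. The exponent of $S^7$ is now known to be $8$ or $16$, and that of $S^9$ is $16$ or $32$. We do not prove the conjecture for $S^7$, $S^9$, or $S^{11}$, where our bounds are too large by a factor of $2$, nor for spheres of dimension greater than $13$.

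\subsection{Relation to prior work}
Selick's bound is recorded as the best known in~\cite{Theriault} and is still the bound quoted in~\cite{Eldridge}. The recent counterexamples to Barratt's conjecture on spaces of finite characteristic~\cite{HWY,IKMS} concern a different exponent problem.

Several of our ingredients are classical. Lifting the Hopf invariant to mod $2$ homotopy is an idea of Cohen~\cite{Cohen}. The first formula of Proposition~\ref{prop:eta} is a case of the correction term to the Barratt--Hilton formula, due to Barratt and Toda; see~\cite[Chapter~III]{Toda}. We prove it because we need it for sources other than spheres. The construction in Theorem~\ref{thm:proj} is the geometric Hopf invariant of Crabb and Ranicki~\cite{Crabb,CR}. Its use to factor a class through a projective space follows Segal's approach~\cite{Segal} to the Kahn--Priddy theorem~\cite{KP}.

\section{Hopf invariants and the EHP sequence}\label{sec:hopf}

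\noindent All spaces and groups are localized at $2$. We use Toda's names for generators, and we take the groups and relations in low stems from~\cite{Toda}. In particular, $\eta_3^3=2\nu'$, $\eta_5^3=4\nu_5$, and $\pi_4^s=\pi_5^s=0$. We write $[k]$ for a self-map of a sphere of degree $k$. We have $[k]\circ f=kf$ whenever $f$ is a suspension or its target is an H-space.

For a map $f$ out of a triple suspension, $f\eta$ denotes precomposition with $\eta\wedge1$. Postcomposition is always written $\eta_m\circ f$. For $f\colon A\to S^m$ with $A$ a suspension, the two ways of factoring $\eta_2\wedge f$ give the Barratt--Hilton formula
\begin{equation}\label{eq:BH}
(E^2f)\eta=\eta_{m+2}\circ E^3f .
\end{equation}

The EHP sequence is induced by James' fibration
\[
\Omega^2S^{2m+1}\xrightarrow{\,P\,}S^m\xrightarrow{\,E\,}\Omega S^{m+1}\xrightarrow{\,H\,}\Omega S^{2m+1}.
\]
We have $PE^2b=\pm[\iota_m,\iota_m]\circ b$. The James--Hopf invariant is natural, in the sense that $H(Eg\circ f)=E(g\wedge g)\circ Hf$ for a map of spheres $g$. In particular,
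\begin{equation}\label{eq:minus}
H([-1]\circ f)=Hf .
\end{equation}

A pointed map $T\colon\Omega^kS^a\to\Omega^lS^b$ sends a map $f\colon\Sigma^kA\to S^a$ to a map $Tf\colon\Sigma^lA\to S^b$. This operation is additive when $A$ is a suspension, and it satisfies
\begin{equation}\label{eq:nat}
T(f\circ\Sigma^kg)=Tf\circ\Sigma^lg .
\end{equation}
We use the same letter for $T$ and its loopings. The value of $k$ will matter in Section~\ref{sec:eta}.

\begin{proposition}[\cite{Richter}]\label{prop:richter}
For $n\ge1$, and for a suitable choice of the sign of $P$, the composite
\[
\Omega^3S^{4n+1}\xrightarrow{\,P\,}\Omega S^{2n}\xrightarrow{\,H\,}\Omega S^{4n-1}\xrightarrow{\,E^2\,}\Omega^3S^{4n+1}
\]
is homotopic to the squaring map $2$.
\end{proposition}

The reduced diagonal of a suspension $S^1\wedge X'$ has the null-homotopy
\[
(r,x)\longmapsto(r+s,x)\wedge(r-s,x),\qquad 0\le s\le\infty,
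\]
where $S^1=\R\cup\{\infty\}$. A map of suspensions $f\colon A\to X$ therefore gives two null-homotopies of $\Delta_Xf=(f\wedge f)\Delta_A$, one from the source and one from the target. Let $\lambda f\colon\Sigma A\to X\wedge X$ be their difference. It is immediate from the definition that
\begin{equation}\label{eq:comp}
\lambda(g\circ f)=\lambda g\circ Ef+(g\wedge g)\circ\lambda f .
\end{equation}
The invariant $\lambda$ vanishes on suspensions. Cutting the half-plane of points $(r+s,r-s)$ into two triangles and a quadrant shows that it satisfies the Cartan formula. These properties characterize the second Hopf invariant of Boardman and Steer, which gives the first part of the next proposition.

\begin{proposition}[\cite{BS,Hilton}]\label{prop:BS}
Let $m\ge2$.
\begin{enumerate}
\item For a map $f$ from a double suspension to $S^m$, we have $\lambda f=\pm EHf$.
\item If $x\in\pi_t(S^m)$ satisfies $PE^2Hx=0$, then $[k]\circ x=kx$ for all $k$.
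\end{enumerate}
\end{proposition}

\noindent For the second part, recall that Whitehead products of length at least three in $\iota_m$ vanish at the prime $2$. Hilton's formula therefore reads
\[
[k]\circ x=kx+\tbinom k2[\iota_m,\iota_m]\circ h_2(x).
\]
Boardman and Steer show that the Hilton--Hopf invariant $h_2$ satisfies $Eh_2=\pm EH$, so the last term is a multiple of $PE^2Hx$.

\subsection{Desuspending multiplication by two}
Let $M=S^3\cup_2e^4$, with inclusion $i$ and pinch map $q$. Twice the identity of $M$ is $i\eta_3q$. The homotopy in Proposition~\ref{prop:richter} induces a map from the fiber of $P$ to the fiber of $2$, namely
\begin{equation}\label{eq:Hbar}
\bar H\colon\Omega^3S^{2n+1}\to\Map_*(M,S^{4n+1}),\qquad i^*\bar H=H,\qquad \bar HE=\pm q^*E^2H .
\end{equation}
In particular, $2H=0$ on the homotopy groups of odd spheres in the degrees that we use.

\begin{proposition}\label{prop:j}
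Let $n=1$ or $3$. There are maps
\[
j\colon\Omega^2S^{2n+1}\to\Omega S^{2n}\qquad\text{and}\qquad\zeta\colon\Omega^3S^{2n+1}\to\Omega^4S^{4n+1}
\]
such that $Ej=2$ and, for every map $f$ from a fourfold suspension to $S^{2n+1}$,
\begin{equation}\label{eq:zeta}
E^2Hjf=(Hf)\eta+2\zeta f .
\end{equation}
Consequently $j'=j-P\zeta$ satisfies $Ej'f=2f$ and $E^2Hj'f=(Hf)\eta$.
\end{proposition}

\begin{proof}
Since $S^{2n+1}$ is an H-space, $[-1]$ induces the inverse on its loop space. By \eqref{eq:minus} we have $H=-H$ on $Z_2=\Omega^2S^{2n+1}$. The squaring map of $Z_2$ therefore lifts through $E$, and we let $j$ be a lift.

Put $Z=\Omega^3S^{2n+1}$. The deviation of $\bar H$ from being an H-map is a map out of $Z\wedge Z$. It lifts through $q^*$, because $i^*\bar H=H$ is an H-map. Hence $\bar H\circ2=2\bar H+q^*\epsilon$, where $\epsilon\colon Z\to\Omega^4S^{4n+1}$ factors through the reduced diagonal of $Z$. Now
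\[
\pm q^*E^2Hj=\bar HEj=2\bar H+q^*\epsilon=q^*(\eta^*H+\epsilon).
\]
The kernel of $q^*$ consists of the multiples of $2$. So $E^2Hj=\eta^*H+\epsilon+2\zeta$ for some map $\zeta$ out of $Z$. The map $\epsilon$ vanishes on maps from suspensions to $Z$, which proves \eqref{eq:zeta}. The last assertion follows from Proposition~\ref{prop:richter}.
\end{proof}

\begin{proposition}\label{prop:five}
Let $t\ge 20$. Every $z\in\pi_t(S^3)$ satisfies $2E^2z=(Hz)\eta^2$. If $x\in\pi_{t+2}(S^5)$ satisfies $x\eta^2=0$, then $4x=0$.
\end{proposition}

\begin{proof}
Write $j'z=\eta_2\circ w$ with $w\in\pi_{t-1}(S^3)$. By \eqref{eq:BH},
\[
2E^2z=\eta_5\circ E^3w=(E^2w)\eta .
\]
By Proposition~\ref{prop:j} and the suspension of \eqref{eq:comp},
\[
(Hz)\eta=E^2H(\eta_2\circ w)=\pm E^2w+\eta_5^2\circ E^2Hw .
\]
Compose this equation with $\eta$. The last term becomes $\eta_5^3\circ E^3Hw=\nu_5\circ E^3(4Hw)$, which is zero. This proves the first assertion.

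For the second, put $z=HPx$, so that $E^2z=2x$. Then $4x=(Hz)\eta^2=HHP(x\eta^2)=0$.
\end{proof}

\subsection{Stunted projective spaces}
Write $P_a^b=\RP^b/\RP^{a-1}$. In the following theorem $A$ is the $N$-fold suspension of a finite complex of dimension at most $3$, and $N\ge20$. All maps between the source complexes below are then in the stable range.

\begin{theorem}\label{thm:proj}
For $m=5,6$ and $f\colon\Sigma^mA\to S^m$ there is a class
\[
\gamma_m(f)\colon\Sigma^{m+1}A\wedge\RP^7_+\to S^{m+8},
\]
additive in $f$, such that $\gamma_6(Ef)=E\gamma_5(f)$. For $m=6$ this class is pulled back from a class $\Gamma(f)\colon\Sigma^7A\wedge P_2^7\to S^{14}$, natural in $A$, with the following properties.
\begin{enumerate}
\item There is a class $p\in\pi_7^s(P_2^7)$, of degree $\pm2$ on the top cell, such that $E^8f=\Gamma(f)\circ(1\wedge p)$.
\item The restriction of $\Gamma(f)$ to $\Sigma^7A\wedge P_2^4$ is the suspension of a map
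\[
\Gamma'\colon\Sigma^6A\wedge P_2^4\to S^{13}
\]
whose restriction to $\Sigma^6A\wedge S^2$ is $\pm E^2Hf$.
\item The class $\lambda\Gamma'$ is the pinch map $\Sigma^7A\wedge P_2^4\to\Sigma^{11}A$ followed by $h(Hf)$, for a fixed pointed map $h\colon\Omega^6S^{11}\to\Omega^{11}S^{26}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The groups $[\Sigma^mA,S^m]$ are finite before localization, so we may represent $f$ by a map to the unlocalized sphere.

\smallskip
\textit{Step 1: the construction.}
Let $L$ denote the sign representation of $C_2$, and also the Hopf line bundle. Write $VL$ for $V\otimes L$. Let $W=\R^m$ be a subspace of the octonions $\Oct$. Identify $S^{W\oplus WL}$ with $S^W\wedge S^W$ by $(w,w')\mapsto(w+w')\wedge(w-w')$.

There are two equivariant maps $A\wedge S^{W\oplus WL}\to S^{W\oplus WL}$ which restrict to $f$ on fixed points:
\[
I(f)=f\wedge1_{S^{WL}},\qquad \mathrm{Sq}(f)(a,w,w')=f(a,w+w')\wedge f(a,w-w').
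\]
Both are additive in $f$, since $A$ is a suspension. Restriction to fixed points is split by $I$, so $I(f)-\mathrm{Sq}(f)$ comes from a unique equivariant class
\[
c(f)\colon A\wedge S^W\wedge(S^{WL}/S^0)\to S^{W\oplus WL}.
\]
On the ray spanned by a unit vector of $W$, the maps $I(f)$ and $\mathrm{Sq}(f)$ are the two null-homotopies in the definition of $\lambda$. So $c(f)$ restricts on each ray to $\pm\lambda f=\pm EHf$.

Smash $c(f)$ with $S^{W^\perp L}$ to obtain an equivariant map
\begin{equation}\label{eq:twisted}
A\wedge S^W\wedge(S^{\Oct L}/S^{W^\perp L})\to S^{W\oplus\Oct L}.
\end{equation}
On the ray spanned by $u\in S^7$, multiply the $\Oct L$-coordinate of the value by the octonion $u$. The result is invariant under $u\mapsto-u$. It therefore defines a map $\Sigma^{m+1}A\wedge P_{8-m}^7\to S^{m+8}$. For $m=6$ we call this map $\Gamma(f)$, and in both cases we let $\gamma_m(f)$ be its pullback to $\RP^7_+$.

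The maps $I(Ef)$ and $\mathrm{Sq}(Ef)$ are obtained from $I(f)$ and $\mathrm{Sq}(f)$ by smashing with $S^{\R\oplus L}$. Since restriction to fixed points is also split for maps out of $A\wedge S^{W\oplus\Oct L}$, it follows that $\gamma_6(Ef)=E\gamma_5(f)$.

\smallskip
\textit{Step 2: proof of (1).}
Now let $m=6$. Forget the group action, and pull \eqref{eq:twisted} back along $S^{\Oct}\to S^{\Oct}/S^{W^\perp}$. We obtain $E^8f$, because $\mathrm{Sq}(f)$ factors nonequivariantly through the reduced diagonal of $A$.

The map \eqref{eq:twisted} is trivial on the rays in $W^\perp$. On the complement of $S(W^\perp)$ in $S^7$, the map $S^7\to SO(8)$ given by multiplication is null-homotopic. So multiplying by $u$ does not change the nonequivariant homotopy class. This proves (1), with $p$ the composite $S^8\to S^{\Oct}/S^{W^\perp}\to\Sigma P_2^7$.

\smallskip
\textit{Step 3: proof of (2).}
The space $P_2^7$ is the Thom space of $2L=W^\perp L$ over the projective space of $W$, and $P_2^4$ is the Thom space of $2L$ over $\RP^2$. Away from $S(W^\perp)$ we may deform $u$ equivariantly to its normalized component in $W$. Thus $\Gamma(f)$ is induced on $P_2^4$ by the fiberwise map over $\RP^2$
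\begin{equation}\label{eq:fiberwise}
c(f)\wedge1\colon\ \Sigma^6A\wedge S^{\R}\wedge S^{2L}\to S^{W\oplus WL}\wedge S^{2L},
\end{equation}
together with a trivialization of $W\oplus WL\oplus2L$.

Choose a disc $D\subset\RP^2$ and trivialize $L$ over it. After a fiberwise homotopy, $c(f)$ is given over every point of $D$ by the same map $v\wedge1_{S^{\R}}$, where $v=\pm Hf\colon\Sigma^6A\to S^{11}$. Let $\mathbf e$ and $\mathbf e'$ be the unit vectors in this last coordinate of the source and the target.

The complement of the interior of $D$ has the homotopy type of a circle. We can therefore choose a section $\mathbf s$ of $2L$ and a function $\beta$ supported in the interior of $D$ which have no common zero. Put
\[
\mathbf a=\beta\mathbf e+\mathbf s,\qquad\mathbf b=\beta\mathbf e'+\mathbf s .
\]
These are nowhere zero sections of $\R\oplus2L$ and of $W\oplus WL\oplus2L$.

The map \eqref{eq:fiberwise} is the smash product of a fiberwise map
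\[
g\colon\Sigma^6A\wedge S^{\mathbf a^\perp}\to S^{\mathbf b^\perp}
\]
with the isometry $\R\mathbf a\to\R\mathbf b$. Outside $D$ this holds because \eqref{eq:fiberwise} is the identity in the direction of $2L$. Over $D$ it holds because \eqref{eq:fiberwise} equals $v\wedge1_{S^{\R\oplus2L}}$.

Every map $\RP^2\to S^{13}$ is null-homotopic. After a homotopy of the trivialization we may therefore assume that $\mathbf b$ has constant direction, so that $\mathbf b^\perp=\R^{13}$. The Thom space of $\mathbf a^\perp$ has the same suspension as $P_2^4$. Hence $g$ induces the required desuspension $\Gamma'$. The bottom cell is the fiber over a point of $D$, and there $g$ is $\pm E^2v$.

\smallskip
\textit{Step 4: proof of (3).}
To compute $\lambda\Gamma'$ we may define the two null-homotopies by translating along any nowhere zero sections of the source bundle $\R^6\oplus\mathbf a^\perp$ and the target bundle $\R^{13}$. Indeed, in these ranks any two such sections over $\RP^2$ are homotopic.

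Outside the interior of $D$, the map $g$ is a smash product with the identity of the line $\mathbf s^\perp\subset2L$. This line bundle is trivial, because $2L$ is orientable. Let $\mathbf c$ be a unit section of it. Over $D$ we have $g=v\wedge1_{S^{\mathbf a^\perp}}$. Extend $\mathbf c$ over $D$ as a nowhere zero section of the rank three bundle $\R\oplus\mathbf a^\perp$. We read the first summand as a coordinate of $S^6$ in the source, and as a coordinate of $S^{11}$ in the target.

The two null-homotopies defined by $\mathbf c$ agree outside the interior of $D$. Their difference therefore factors through $\Sigma^7A\wedge S^2\wedge(D/\partial D)=\Sigma^{11}A$. Over $D$ it is given, at each point $a\in A$, by a fixed formula in $v(a,-)\in\Omega^6S^{11}$. This formula defines $h$.
\end{proof}

\section{Composition with \texorpdfstring{$\eta^2$}{eta squared} on the 7-sphere}\label{sec:eta}

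\noindent Throughout this section, $j$, $j'$, and $\zeta$ are the maps of Proposition~\ref{prop:j} for $n=3$.

\subsection{A commutation formula}

\begin{proposition}\label{prop:eta}
There is a class $\tau\in\pi_{14}(S^7)$ such that every map $y$ from a triple suspension to $S^7$ satisfies
\begin{align*}
y\eta&=\eta_7\circ Ey+\tau\circ EHy,\\
y\eta^2&=\eta_7^2\circ E^2y+(\tau\eta)\circ E^2Hy .
\end{align*}
\end{proposition}

\begin{proof}
Let $G$ be a topological group and let $g\colon X\to G$ be a map from a suspension $X=S^1\wedge X'$. The commutator map $\langle g,g\rangle\colon X\wedge X\to G$ is trivial on the diagonal. Composing it with the null-homotopy of the diagonal gives a map $\kappa(g)\colon\Sigma X\to G$.

We claim that $\kappa(g)=g\eta$ when $X$ is a double suspension. Consider first the inclusion of $S^1$ into its free topological group, which is equivalent to $\Omega S^2$. The diagonal cuts $S^1\wedge S^1$ into two halves. They contribute equally to the Samelson square, since transposition reverses the orientation and inverts the commutator. The Samelson square is adjoint to $\pm2\eta_2$, so here $\kappa$ is adjoint to $\pm\eta_2$. In general, $\kappa$ is natural for homomorphisms and is formed separately at each point of $X'$. Thus $\kappa(g)$ is adjoint to
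\[
S^3\wedge X'\xrightarrow{\ \pm\eta_2\wedge1\ }S^2\wedge X'\longrightarrow BG,
\]
and the claim follows.

Now take $G\simeq\Omega S^8$, and let $g\colon S^7\to G$ be the suspension map. By the definition of $\lambda$,
\[
\kappa(g\circ y)-\kappa(g)\circ Ey=\pm\langle g,g\rangle\circ\lambda y .
\]
Since $S^7$ is an H-space, $g$ has a retraction $r\colon G\to S^7$. Applying $r$ gives the first formula with $\tau=r\langle g,g\rangle$. The signs do not matter because $2Hy=0$.

The retraction also shows that $E$ is injective on maps into $S^7$. By \eqref{eq:BH}, it follows that
\[
(\alpha\circ Eb)\eta=(\alpha\eta)\circ E^2b
\]
for $\alpha\colon S^{a+1}\to S^7$ and $b\colon B\to S^a$ with $B$ a suspension. The second formula now follows by composing the first with $\eta$.
\end{proof}

\begin{proposition}\label{prop:kill}
For every map $y$ from a triple suspension to $S^7$, we have $j(y\eta^2)=0$.
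\end{proposition}

\begin{proof}
The map $j$ is defined on $\Omega^2S^7$. By \eqref{eq:nat} and Proposition~\ref{prop:eta},
\[
j(y\eta^2)=j(\eta_7^2)\circ Ey+j(\tau\eta)\circ EHy .
\]
Here $j(\eta_7^2)=2\iota_6\circ\eta_6^2=0$. The class $j(\tau\eta)\in\pi_{14}(S^6)$ suspends to $2\tau\eta=0$. So it is a multiple of $P(\nu_{13})=\pm2\bar\nu_6$~\cite[Chapter~VII]{Toda}. Since $2Hy=0$, the second term also vanishes.
\end{proof}

\begin{example}
The class $y=\sigma'\in\pi_{14}(S^7)$ has $y\eta^2\ne0$. We have $jy=\pm\sigma''$. Toda's relation $\sigma''\eta=4\bar\nu_6$ shows that $(jy)\eta$ is nonzero, while $(jy)\eta^2=0$.
\end{example}

When the source is a sphere, we can gain one more suspension.

\begin{proposition}\label{prop:three}
Let $y\in\pi_t(S^7)$ with $t\ge27$.
\begin{enumerate}
\item We have $(\zeta y)\eta^2=0$, and hence $(j'y)\eta^2=0$.
\item For every pointed map $d\colon\Omega^3S^7\to\Omega^7S^{13}$, we have $(dy)\eta^2=0$.
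\end{enumerate}
\end{proposition}

\begin{proof}
By naturality, $H(\eta_5^2\circ y)=\eta_9^4\circ Hy=0$. So $\eta_5^2\circ y=Ea$ for some $a\in\pi_{t-1}(S^4)$. Put $v=Hj'y$, so that $E^2v=(Hy)\eta$. Composing the first formula of Proposition~\ref{prop:eta} with $\eta$ gives
\[
y\eta^2=\iota_7\circ E^3a+\tau\circ E^3v .
\]
By \eqref{eq:nat}, the value of a map out of $\Omega^3S^7$ on $y\eta^2$ is therefore determined by its values on $\iota_7$ and $\tau$.

For $d$, these values lie in $\pi_{11}(S^{13})=0$ and $\pi_{18}(S^{13})=0$. This proves (2). For $\zeta$, they lie in $\pi_8(S^{13})=0$ and $\pi_{15}(S^{13})=\Z/2\{\eta_{13}^2\}$. So $\zeta(y\eta^2)$ is a multiple of
\[
\eta_{13}^2\circ E^4v=\eta_{13}^3\circ E^3Hy=\nu_{13}\circ E^3(4Hy)=0 .
\]
Together with Proposition~\ref{prop:kill}, this proves (1).
\end{proof}

\subsection{A secondary composition}
Let $C=S^0\cup_{\eta^2}e^3$ be the stable cofiber of $\eta^2$, and again write $i$ for the inclusion of the bottom cell. The cofiber sequence gives
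\begin{equation}\label{eq:piC}
\pi_3^sC=\Z\oplus\Z/4\{i\nu\},\qquad\pi_4^sC=0,\qquad\pi_5^sC=\Z/2\{\xi\},
\end{equation}
where $\xi$ projects to $\eta^2$ on the top cell.

\begin{theorem}\label{thm:secondary}
Let $y\in\pi_t(S^7)$ with $t\ge27$. Then $j'y$ has an extension $\bar x\colon\Sigma^{t-1}C\to S^6$ such that $E^2H(\bar x)\circ\xi=0$.
\end{theorem}

\begin{proof}
\textit{Step 1: regular extensions.}
We arrange that $H$ always acts in the last loop coordinate. Let $\rho\colon\Omega^3S^7\to\Omega^5S^7$ be precomposition with $\eta_2^2\wedge1_{S^1}$. Fix a homotopy between the two maps
\[
\eta_{t-5}^2\wedge1_{S^4},\quad 1_{S^{t-3}}\wedge\eta_2^2\ \colon\ S^{t+1}\to S^{t-1},
\]
and smash it with the last coordinate $S^1$.

Let $K\colon\Omega^5S^7\to Y$ be a pointed map, and regard $Ky$ as a map $S^{t-5}\to Y$. Our fixed homotopy joins $Ky\circ\eta^2$ to $K\rho y$. A null-homotopy of the map $K\rho\colon\Omega^3S^7\to Y$ thus determines an extension of $Ky$ over $\Sigma^{t-5}C$. We call such an extension \emph{regular}. Regular extensions are carried along by homotopies of $K$ and by maps out of $Y$. They can be added when $Y$ is a loop space.

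Suppose that $Y=\Omega^6S^{13}$. Two null-homotopies of $K\rho$ differ by a map $d\colon\Omega^3S^7\to\Omega^7S^{13}$. The corresponding extensions differ by $dy$ on the top cell. Their composites with $\xi$ therefore differ by $(dy)\eta^2$, which vanishes by Proposition~\ref{prop:three}.

So whenever $K\rho$ is null, the composite of a regular extension with $\xi$ is a well-defined class $B(K)\in\pi_{t+6}(S^{13})$. This class is additive in $K$. By \eqref{eq:zeta} we have $E^2Hj=K_1+K_2$ on $\Omega^5S^7$, where
\[
K_1z=(Hz)\eta,\qquad K_2z=\zeta(2z).
\]

\smallskip
\textit{Step 2: $B(K_2)=0$.}
The map $2\circ\rho$ is precomposition with a null-homotopic map $S^5\to S^3$. Choose a null-homotopy of that map of spheres. The resulting regular extension of $2y$ has the form $y\circ\chi$ for a map $\chi\colon\Sigma^tC\to S^t$. Since $\chi\circ\xi\in\pi_5^s=0$, applying $\zeta$ gives $B(K_2)=0$.

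\smallskip
\textit{Step 3: $B(K_1)=0$.}
The map $H$ commutes strictly with $\rho$ and with our fixed homotopy, since neither involves the last coordinate. We may assume that $i^*\bar H=H$ holds strictly in \eqref{eq:Hbar}. Then $K_1\rho$ sends $z\in\Omega^3S^7$ to the composite
\[
S^6\xrightarrow{\ \eta_3^3\ }S^3\xrightarrow{\ i\ }M\xrightarrow{\ \bar Hz\ }S^{13}.
\]
Since $\eta_3^3=2\nu'=[2]\circ\nu'$, we can choose a null-homotopy of $i\eta_3^3$. The resulting regular extension is $\bar Hy\circ\chi$, where $\chi\colon\Sigma^{t+1}C\to\Sigma^{t-3}M$ extends $i\eta$.

Write $M_0=S^0\cup_2e^1$ for the Moore spectrum. The class $\chi\circ\xi\in\pi_6^s(M_0)$ lies in the stable Toda bracket
\[
\langle i\eta,\eta^2,\eta^2\rangle\subset\langle i\eta,\eta^3,\eta\rangle=\langle i\eta,4\nu,\eta\rangle .
\]
The last bracket contains $\langle i\eta,\nu,4\eta\rangle$, and hence contains zero. Its indeterminacy is $i\eta\,\pi_5^s+\pi_5^s(M_0)\eta$, which is zero. Thus $\chi\circ\xi=0$ and $B(K_1)=0$.

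\smallskip
\textit{Step 4: conclusion.}
Apply Proposition~\ref{prop:kill} to the evaluation map $\Sigma^3\Omega^3S^7\to S^7$. It shows that $j\rho$ is null, so $jy$ has a regular extension $\bar x_0$. Then $E^2H\bar x_0$ is a regular extension for $E^2Hj$, and
\[
E^2H(\bar x_0)\circ\xi=B(K_1)+B(K_2)=0 .
\]
By Proposition~\ref{prop:three}, the class $\zeta y$ has an extension $\bar\zeta$ over $\Sigma^{t+1}C$. Put $\bar x=\bar x_0-P\bar\zeta$, which extends $j'y$. By Proposition~\ref{prop:richter},
\[
E^2H(P\bar\zeta)\circ\xi=\bar\zeta\circ2\xi=0,
\]
and the theorem follows.
\end{proof}

\section{Results}\label{sec:results}

\noindent Toda's tables show that $8$ annihilates $\pi_t(S^7)$ for $8\le t\le26$. In proving Theorem~\ref{thm:seven} we therefore fix $y\in\pi_t(S^7)$ with $t\ge27$.

\subsection{The exponent of the 7-sphere}
By \eqref{eq:minus}, the self-map $f\mapsto f-[-1]\circ f$ of $\Omega^2S^6$ lifts through $E$ to a map $\partial\colon\Omega^2S^6\to\Omega S^5$. Put
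\[
x'=j'y\in\pi_{t-1}(S^6),\qquad x=\partial x'\in\pi_{t-2}(S^5).
\]
We have $PE^2Hx'=P((Hy)\eta)=(PHy)\eta=0$. So $[-1]\circ x'=-x'$ by Proposition~\ref{prop:BS}. It follows that
\begin{equation}\label{eq:chain}
Ex'=2y,\qquad Ex=2x',\qquad 2Hx'=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:seven}(1)]
By Proposition~\ref{prop:three} we have $x\eta^2=\partial(x'\eta^2)=0$. Proposition~\ref{prop:five} then gives
\begin{equation}\label{eq:fourx}
4x=0 .
\end{equation}
Therefore $16y=E^2(4x)=0$.
\end{proof}

\subsection{The image in the 13-sphere}
The plan is to find a second desuspension of $2E^8x'$ to $S^{13}$ which is visibly killed by the degree two map.

\begin{proof}[Proof of Theorem~\ref{thm:seven}(2)]
\textit{Step 1: a stable calculation.}
Since $\RP^7$ is parallelizable, there is a class $\omega\in\pi_7^s(\RP^7_+)$ of degree $\pm1$ on the top cell. We use the same letter for its image in $P_2^7$. With a suitable choice of sign, the class $p$ of Theorem~\ref{thm:proj} is $p'+2\omega$, where $p'\in\pi_7^s(P_2^6)$.

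The group $\pi_7^s(P_5^6)=\pi_2^s(M_0)$ is cyclic of order $4$. Its element of order $2$ is $\eta^2$ on the bottom cell, which maps to zero in $C\wedge P_5^6$. So $i\wedge2p'\in\pi_7^s(C\wedge P_2^6)$ lifts to a class
\[
\mu\in\pi_7^s(C\wedge P_2^4).
\]
By \eqref{eq:piC}, the group $\pi_7^s(C\wedge P_3^4)=\pi_4^s(C\wedge M_0)$ has order $2$, and it maps isomorphically onto $\{0,2i\nu\}\subset\pi_3^sC$. We draw two conclusions:
\begin{enumerate}
\item[(a)] $2\mu$ comes from $\pi_7^s(C\wedge S^2)=\{0,\xi\}$;
\item[(b)] the image of $\mu$ in $\pi_7^s(C\wedge S^4)$ is $0$ or $2i\nu$.
\end{enumerate}

\smallskip
\textit{Step 2: a desuspension.}
Let $\bar x$ be the extension of $x'$ given by Theorem~\ref{thm:secondary}. Let $\Gamma'$ be the map that Theorem~\ref{thm:proj} associates to $\bar x$, with $A=\Sigma^{t-7}C$. Define
\[
b=\Gamma'\circ\mu+2\gamma_5(x)\circ\omega\in\pi_{t+6}(S^{13}).
\]
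By naturality, $\Gamma(x')=\Gamma(\bar x)\circ(i\wedge1)$. By \eqref{eq:chain}, $4\gamma_6(x')=2\gamma_6(Ex)=2E\gamma_5(x)$. Hence
\[
2E^8x'=\Gamma(x')\circ(2p'+4\omega)=\Gamma(\bar x)\circ(i\wedge2p')+4\gamma_6(x')\circ\omega=Eb .
\]

\smallskip
\textit{Step 3: the class $b$ is killed by $[2]$.}
We have $2b=\Gamma'\circ2\mu+\gamma_5(4x)\circ\omega$. The second term vanishes by \eqref{eq:fourx}. By (a) and Theorem~\ref{thm:proj}(2), the first term is a multiple of $E^2H(\bar x)\circ\xi$, which vanishes by Theorem~\ref{thm:secondary}. So $2b=0$.

Next we compute $\lambda b=\pm EHb$. The second summand of $b$ contributes nothing, because $2H=0$ on $\pi_*(S^{13})$. By (b) and Theorem~\ref{thm:proj}(3), the contribution of the first summand is a multiple of
\[
h(H\bar x)\circ2i\nu=h(2Hx')\circ\nu .
\]
This vanishes by \eqref{eq:chain}. Thus $EHb=0$, and Proposition~\ref{prop:BS} gives $[2]\circ b=2b=0$.

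\smallskip
\textit{Step 4: conclusion.}
The connecting map $\Omega S^{14}\to S^{13}$ of the unit tangent bundle of $S^{14}$ has degree $\pm2$ on the bottom cell. So postcomposition with $[2]$ annihilates the kernel of $E\colon\pi_*(S^{13})\to\pi_{*+1}(S^{14})$. By Step 2, the class $2E^7x'-b$ lies in this kernel. Therefore
\[
8E^6y=4E^7x'=[2]\circ(2E^7x')=[2]\circ b=0. \qedhere
\]
\end{proof}

\subsection{Bounds on the exponents of odd spheres}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
James showed that four times any class on $S^{2n+1}$ is a double suspension~\cite{James}. When $n$ is even, twice any class is already a double suspension, by Proposition~\ref{prop:richter}. Induction on $n\ge3$ now shows that every torsion class $w\in\pi_*(S^{2n+1})$ satisfies
\[
2^{\lceil3n/2\rceil-5}\,w=E^{2n-6}y
\]
for some torsion class $y\in\pi_*(S^7)$. By Theorem~\ref{thm:seven}, the right-hand side is annihilated by $16$, and by $8$ if $n\ge6$. For $n=6$ this gives $2^7w=0$.
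\end{proof}

\begin{table}[ht]
\centering
\caption{Upper bounds for the $2$-primary exponent of $S^{2n+1}$. An entry $e$ stands for $2^e$.}
\label{tab:bounds}
\begin{tabular}{lcccccccc}
\toprule
 & $S^3$ & $S^5$ & $S^7$ & $S^9$ & $S^{11}$ & $S^{13}$ & $S^{15}$ & $S^{17}$\\
\midrule
James and Selick & 2 & 3 & 5 & 6 & 8 & 9 & 11 & 12\\
Theorem~\ref{thm:main} & -- & -- & 4 & 5 & 7 & \textbf{7} & 9 & 10\\
Conjecture & 2 & 3 & 3 & 4 & 6 & \textbf{7} & 7 & 8\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Remaining cases}
Table~\ref{tab:bounds} compares our bounds with the conjecture. The classes $\nu_7$ and $\sigma_9$ have orders $8$ and $16$, so the exponents of $S^7$ and $S^9$ are now determined up to a factor of $2$. For $S^{13}$ we have proved the conjectured upper bound; we do not claim that a class of order $128$ exists.

The conjecture for $S^9$ and $S^{11}$ would follow if $E^6$ could be replaced by $E^2$ in Theorem~\ref{thm:seven}(2). Our argument does not reach this, because both Theorem~\ref{thm:proj} and Theorem~\ref{thm:secondary} take their values in $S^{13}$ or above.

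\end{document}
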